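\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ba}{\mathbf a}
\newcommand{\IG}{h^{\mathrm{IG}}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
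\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\title{Sharp estimates for harmonic functions on mated-CRT maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gwynne, Miller, and Sheffield bounded the Dirichlet energy of a discrete harmonic function on the $\gamma$-mated-CRT map with cell mass $\ep$ by a constant times the continuum energy. We show that the ratio of the two energies converges to a deterministic constant, and we find the rate. For smooth data the error is at most $\ep^{\theta\wedge\omega-o(1)}$ and at least $\ep^{\theta+o(1)}$, where $\theta=(\sqrt{Q^2+4}-Q)/(2\gamma)$, $Q=2/\gamma+\gamma/2$, and $\omega=\gamma^2/(4-\gamma^2)$. The bounds match for $\gamma\ge\gamma_0\approx1.016$. In particular, the exponent is $1/4$ for $\gamma=\sqrt{8/3}$. For every $\gamma\in(0,2)$ we also prove that harmonic functions are Lipschitz down to the size of the largest cell, and that the longest edge in the Tutte embedding has length $\ep^{2/(2+\gamma)^2+o(1)}$.
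\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Random planar maps are discrete models of Liouville quantum gravity (LQG), and one would like to know how closely potential theory on such a map follows that of the plane. We study this question for mated-CRT maps. Fix $\gamma\in(0,2)$ and a two-sided Brownian motion $(L,R)$ with correlation $-\cos(\pi\gamma^2/4)$. The map $\cG^\ep$ has vertex set $\ep\ZZ$, and $x<y$ are adjacent when
\begin{equation}\label{eq:adj}
\Big(\inf_{[x-\ep,x]}L\Big)\vee\Big(\inf_{[y-\ep,y]}L\Big)\le\inf_{[x,y-\ep]}L
\end{equation}
or when this holds for $R$. Non-consecutive vertices satisfying both conditions are joined by two edges. The mating-of-trees theorem \cite{DMS} realizes $\cG^\ep$ as the adjacency graph of a random tiling of $\CC$, which lets one compare discrete and continuum harmonic functions.

Gwynne, Miller, and Sheffield \cite[Theorem 1.3]{GMS19} proved that the discrete Dirichlet energy is at most a constant times the continuum energy. They also obtained H\"older continuity and a polynomial bound on the edges of the Tutte embedding, both with unspecified exponents \cite[Theorem 1.5 and Corollary 1.6]{GMS19}. The random walk converges to Brownian motion modulo time parameterization \cite{GMS21,GMS22}, and to Liouville Brownian motion on a time scale known up to constants \cite{BG}; see also \cite{BRG}. For tree-weighted maps, convergence of the Tutte embedding and of the circle packing was proved recently in \cite{Hol,HY}, and \cite{OAI} identifies the limiting Dirichlet form by planar duality. These convergence theorems give no rates. To our knowledge, even the existence of a limit for the energy on the mated-CRT map has not been shown.

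The goal of this paper is to replace the bounds of \cite{GMS19} by asymptotics with explicit exponents. We adapt several ideas from stochastic homogenization: compactness of fluxes \cite{MT}, subadditivity \cite{DM}, regularity by harmonic approximation \cite{AL,AS}, and above all the renormalization of coarse-grained coefficients of Armstrong, Kuusi, and Mourrat \cite{AKM}. Optimal rates for stationary elliptic media go back to \cite{GO}, and a different log-correlated model is treated in \cite{ABK}. Our lower bound uses Chatterjee's coupling criterion \cite{Cha}.

Three features set the present problem apart. The cell size is multifractal. The cells are not local functions of the underlying fields. Finally, the orientations of the cells have long-range correlations.

\subsection{Setup and notation}

Let $h$ be the circle-average embedding of a $\gamma$-quantum cone, with area measure $\mu_h$ and circle averages $h_r(z)$. On the unit disk $\DD$ we can write $h=h^0+\gamma\log(1/|\cdot|)$, where $h^0$ is a whole-plane Gaussian free field (GFF) with $h^0_1(0)=0$. Let $\eta$ be an independent whole-plane space-filling SLE$_{16/\gamma^2}$, parameterized by $\mu_h$-mass with $\eta(0)=0$. The times $x\in\ep\ZZ$ are the \emph{cuts} and the sets $H_x=\eta([x-\ep,x])$ are the \emph{cells}. By \cite[Theorem 1.9]{DMS} we may take $\cG^\ep$ to be the graph of cells, where \eqref{eq:adj} means that two cells share an arc of their left boundaries, and likewise for $R$ and right boundaries.

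For $U\subset\CC$, let $V(U)$ be the set of cells meeting $U$ and $E(U)$ the set of edges between them. For an arbitrarily oriented edge $e=(x,y)$, put $du(e)=u(y)-u(x)$ and $\ell(e)=\diam H_x+\diam H_y$. Set
\[
\cE_U(u)=\sum_{e\in E(U)}|du(e)|^2,\qquad W(U)=\sum_{e\in E(U)}\ell(e)^2,\qquad \osc_Uu=\max_{V(U)}u-\min_{V(U)}u .
\]
If $U$ is open, the \emph{boundary cells} are the cells of $V(U)$ not contained in $U$. A function is \emph{harmonic in $U$} if it is discrete harmonic at the other cells of $V(U)$. We identify $u$ with the function on $\CC$ equal to $u(x)$ on $H_x$.

For a ball $B=B_r(z)$ we write $cB=B_{cr}(z)$. A \emph{grid ball} has radius $2^{-k}$ and center in $(2^{-k}/100)\ZZ^2$. We write $X\preceq Y$ if $X\le CY$, with $C$ deterministic and independent of $\ep$. Events have \emph{polynomially high probability} if they fail with probability $O(\ep^\alpha)$ for some $\alpha>0$, and \emph{superpolynomially high probability} if this is true for all $\alpha$.

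\subsection{Main results}

Put $Q=2/\gamma+\gamma/2$, $\chi=2/\gamma-\gamma/2$, and
\[
\theta=\frac{\sqrt{Q^2+4}-Q}{2\gamma},\qquad \omega=\frac{\gamma^2}{4-\gamma^2},\qquad q_*=\frac{2}{(2+\gamma)^2}.
\]
Let $D$ be a domain with $\overline D\subset\DD$ and let $f:\CC\to\mathbb R$ be continuous. Let $\ff$ be the harmonic extension of $f|_{\partial D}$ to $D$. As in \cite{GMS19}, let $\ff^\ep$ be harmonic in $D$ and equal to $\sup_{H_x\cap\partial D}f$ at each boundary cell $x$.

\begin{thm}[Dirichlet energy]\label{thm:energy}
There is a deterministic $\fa=\fa(\gamma)\in(0,\infty)$ such that the following holds whenever $D$ and $f$ are smooth and $\zeta>0$. With polynomially high probability,
\begin{equation}\label{eq:upper}
\Big|\cE_D(\ff^\ep)-\fa\int_D|\nabla\ff|^2\,dz\Big|\le\ep^{\theta\wedge\omega-\zeta}.
\end{equation}
If $\ff$ is not constant, then
\begin{equation}\label{eq:lower}
\lim_{\ep\to0}\ \sup_{y\in\mathbb R}\ \PP\big[|\cE_D(\ff^\ep)-y|\le\ep^{\theta+\zeta}\big]=0 .
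\end{equation}
\end{thm}

We have $\theta\le\omega$ exactly when $\gamma^6-2\gamma^4+32\gamma^2\ge32$, that is, when $\gamma\ge\gamma_0\approx1.016$. In this range the error is $\ep^{\theta+o(1)}$ in probability, and no other deterministic centering does better. The range includes $\gamma=\sqrt{4/3}$, $\sqrt2$, $\sqrt{8/3}$, and $\sqrt3$.

Smoothness is needed only for the value of the exponent.

\begin{thm}[Rough domains]\label{thm:rough}
Suppose that $\nabla f$ is Lipschitz and that, for some $C$, the $r$-neighborhood of $\partial D$ has area at most $Cr$ for $r\in(0,1)$ and each component of $\partial D$ has diameter at least $1/C$. Then there is $c>0$ such that, with polynomially high probability, $\sup_D|\ff^\ep-\ff|$ and the left side of \eqref{eq:upper} are at most $\ep^c$.
\end{thm}

Our next result improves the H\"older exponent of \cite{GMS19} to $1$ in the interior.

\begin{thm}[Lipschitz continuity]\label{thm:lip}
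Fix $\rho_0<1$ and $q<q_*$. With polynomially high probability, for every ball $B_r(z)\subset B_{\rho_0}(0)$, every $u$ harmonic in $B_r(z)$, and every $s\in[\ep^q,r]$,
\[
\osc_{B_s(z)}u\preceq\frac sr\,\osc_{B_r(z)}u .
\]
\end{thm}

The Tutte embedding $\Phi^\ep$ of $V(D)$ has as coordinates the functions $\ff^\ep$ for $f=\operatorname{Re}z$ and $f=\operatorname{Im}z$.

\begin{thm}[Uniform error and longest edge]\label{thm:edge}
Let $D$ and $f$ be smooth, with $\ff$ not constant, and let $\zeta>0$. With probability tending to $1$,
\[
\ep^{q_*+\zeta}\le\sup_D|\ff^\ep-\ff|\le\ep^{q_*\wedge\omega-\zeta}
\qquad\text{and}\qquad
\ep^{q_*+\zeta}\le\max_{e\in E(D)}|d\Phi^\ep(e)|\le\ep^{q_*-\zeta}.
\]
\end{thm}

The second estimate is sharp for every $\gamma$, and it shows that Theorem~\ref{thm:lip} fails for $q>q_*$. The first is sharp when $q_*\le\omega$, which holds for $\gamma\ge0.882$.

We do not compute $\fa$, and we do not determine the exponent in \eqref{eq:upper} for $\gamma<\gamma_0$. The exponent $\omega$ governs the decay of a mean anisotropy, the function $n$ in Section~\ref{sec:renorm}. We expect $\ep^\omega$ to be the true order of the error for small $\gamma$. To prove this one would have to show that the leading coefficient of $n$ is nonzero, which we have not done.

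\subsection{Outline}

Section~\ref{sec:prelim} shows that the cells in disjoint balls behave like local functions of the fields and independent extra randomness. Section~\ref{sec:det} defines the homogenization error of a ball and derives regularity from its smallness. Section~\ref{sec:qual} constructs $\fa$ and shows that the error is small with superpolynomially high probability. Section~\ref{sec:renorm}, the core of the paper, turns smallness into moment bounds with explicit exponents. The upper bounds in the theorems are proved in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Known estimates}

We use the following facts about the cells of the quantum cone which meet $B_{\rho_0}(0)$, for fixed $\rho_0<1$.
\begin{itemize}
\item[(F1)] The cells meeting a connected set span a connected subgraph. Indeed, times with the same image under $\eta$ are linked by identifications in the trees coded by $L$ and $R$ \cite[Section 8.2]{DMS}, and each identification gives equal or adjacent cells.
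\item[(F2)] \cite[Lemmas 2.7 and 2.8]{GMS19} For $q<q_*$, all cells have diameter at most $\ep^q$ with probability $1-O(\ep^{\alpha(q)})$, where $\alpha(q)>0$ and $\alpha(q)\to\infty$ as $q\to0$. For each $A$ there is $c>0$ such that all balls of radius $\ep^c$ have mass at least $\ep^{1/3}$ with probability $1-O(\ep^A)$. This also holds for $h^0$.
\item[(F3)] \cite[Proposition 3.4 and Remark 3.9]{GHM} Let $\zeta>0$. With superpolynomially high probability in $\delta$, each segment of $\eta$ in $\DD$ of diameter $d\le\delta$ contains a ball of radius $d^{1+\zeta}$.
\item[(F4)] \cite[Lemma 2.6 and its proof]{GMS19} For each $A$ there is $M$ such that, with probability $1-O(\ep^A)$, we have $\DD\subset\eta([-\ep^{-M},\ep^{-M}])$ and all degrees are at most $(\log\ep^{-1})^2$.
\item[(F5)] \cite[Lemma 3.1]{GMS19} For a fixed ball $B$, $W(B)\preceq1$ with polynomially high probability.
\item[(F6)] \cite[Theorem 3.4]{GMS21} The conditional law of the embedded random walk converges in probability to that of Brownian motion modulo time parameterization, uniformly over starting points in compact sets. Hence, in a fixed ball or square, discrete harmonic extensions of continuous data converge uniformly in probability to the continuum ones.
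\end{itemize}
Apply (F3) to the cells of diameter at least $\ep^{M+10}$, and use (F4) to discard the others. This shows that for each $\zeta>0$, with superpolynomially high probability,
\begin{equation}\label{eq:crude}
W(U)\le\ep^{-\zeta}\Big(\area\Big(\bigcup_{x\in V(U)}H_x\Big)+\ep^{10}\Big)\qquad\text{for all }U\subset B_{\rho_0}(0).
\end{equation}

\subsection{Local configurations}

Modulo parameterization, $\eta$ is a function of a whole-plane GFF $\IG$ viewed modulo $2\pi\chi$, whose average $\Theta$ over $\partial\DD$ is uniform \cite{MS}. The segments of $\eta$ in an open set are determined by $\IG$ on any neighborhood of its closure \cite[Lemma 2.4]{GMS19}. Rotating $\eta$ by an angle $\phi$ corresponds to rotating $\IG$ and adding $\chi\phi$.

It is convenient to allow fields other than the cone. An \emph{environment} is a pair $(h,\eta)$, with $\eta$ sampled independently of $h$ and then parameterized by $\mu_h$, such that:
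\begin{itemize}
\item $\eta(0)\notin\DD$;
\item given $h$ outside $\DD$, the field $h|_\DD$ is a zero-boundary GFF plus a harmonic function;
\item $h|_\DD$ has the law of $h^0|_\DD+g$, where $g$ is deterministic and harmonic, $g(0)=0$, and $|g|\le2$.
\end{itemize}
The \emph{standard} environment has $h=h^0$. Cells are defined as before.

Throughout, $t=\log\ep^{-1}$ and $B_0=B_{1/4}(0)$. For $B=B_r(z)$ with $4B\subset\DD$, set
\[
t_B=t+\gamma Q\log(4r)+\gamma h_{4r}(z),\qquad \Theta_B=\IG_{4r}(z).
\]
By the LQG coordinate change formula, mapping $4B$ to $\DD$ and subtracting $h_{4r}(z)$ turns the cells into cells of mass $e^{-t_B}$. The covariance of $h^0$ on $\DD$ is $-\log|z-w|$. Hence $h^0_{4r}(z)$ is centered Gaussian with variance $s=\log(1/4r)$ and is independent of the rescaled field, which is a copy of $h^0|_\DD$. The same applies to $\IG-\Theta$. So in the standard environment $\EE F(t_B)=P_sF(t)$, where $P_s$ is the semigroup with generator $\frac{\gamma^2}2\partial_t^2-\gamma Q\partial_t$. We have
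\begin{equation}\label{eq:Psi}
P_se^{-xt}=e^{s\Psi(x)}e^{-xt},\qquad \Psi(x):=\gamma Qx+\tfrac12\gamma^2x^2 .
\end{equation}
The exponents in our theorems are characterized by
\[
\Psi(2\theta)=2,\qquad\Psi(\omega)=2/\chi^2,\qquad(2Q+4)q_*=2/\gamma .
\]
In the cone, call $B$ \emph{remote} if $4B\subset\DD$ and $|z|\ge8r$. Given $t_B$, the rescaled picture around a remote ball is an environment with parameter $t_B$.

The \emph{configuration} $\cC(B)$ is the collection of cells meeting $B$, viewed as curves parameterized by $[0,1]$, and translated and dilated so that $B$ becomes $B_0$. It determines the graph on $V(B)$. We set $\cC(B)=\dagger$ if one of these cells has diameter greater than $r/100$, or if (F1) fails in $B$.

Consider the finitely many excursions of $\eta$ in $2B$ which hit the closure of $\frac32B$. The \emph{core} of such an excursion is its part between the first and last visits to that closure. The \emph{phase} of a core is its starting time modulo $\ep$. Then $\cC(B)$ is a function of the parameterized cores and their phases: cut the cores accordingly and keep the pieces meeting $B$. (An incomplete piece which meets $B$ produces $\dagger$.) The cores are determined by the fields in $3B$, but the phases are not.

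The \emph{ideal} configuration $\widehat\cC(B)$ is obtained by using independent uniform phases instead. Let $\PP_t$ be the law of $(\Theta,\widehat\cC(B_0))$ in the standard environment. There, the conditional law of $\widehat\cC(B)$ given $(t_B,\Theta_B,\Theta)$ is $\PP_{t_B}[\,\cdot\mid\Theta=\Theta_B]$. Moreover, $\PP_t[\,\cdot\mid\Theta=\chi\phi]$ is the rotation by $\phi$ of $\PP_t[\,\cdot\mid\Theta=0]$.

\begin{lem}\label{lem:phase}
For each $A$ there is $c>0$ such that the following holds in any environment. Let $B_1,\dots,B_n$ be balls of radius at least $\ep^c$, with $2B_i\subset B_{1/2}(0)$ and with the balls $4B_i\subset\DD$ disjoint. Then the laws of $(\IG,(t_{B_i},\cC(B_i))_i)$ and $(\IG,(t_{B_i},\widehat\cC(B_i))_i)$, with all ideal phases independent, are at total variation distance $O(\ep^A)$.
\end{lem}

\begin{proof}
Condition on $\IG$ and list the excursions for all of the balls. In the $j$th excursion, take the part outside the core which lies between the core and time $0$. It has diameter at least $\ep^c/2$. By (F3), outside an event of probability $O(\ep^A)$, each such part contains an open ball $O_j$ of radius $\ep^{2c}$. The curve visits $O_j$ at no other time, because segments with disjoint time intervals overlap in zero mass. In particular there are $O(\ep^{-4c})$ excursions.

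Let $\varphi_j$ be a translate and dilate of a fixed smooth bump, with $0\le\varphi_j\le1$, supported in $O_j$ and equal to $1$ on $\frac12O_j$. Write $h=h'+\sum_jZ_j\varphi_j$, where the $Z_j$ are i.i.d.\ Gaussians of fixed variance, independent of $h'$. The parameterized cores and the $t_{B_i}$ are determined by $h'$. Put $M_j(y)=\int_{O_j}e^{\gamma y\varphi_j}d\mu_{h'}$. The $j$th phase is $\pm M_j(Z_j)$ plus a function of $h'$ and of the $Z_k$ belonging to excursions closer to time $0$. It therefore suffices to show that, given $h'$, each $M_j(Z_j)$ is nearly uniform modulo $\ep$.

By (F2) and the Gaussian tail, if $c$ is small then $m_j:=\int\varphi_j\,d\mu_{h'}\ge\ep^{1/2}$ for all $j$ with probability $1-O(\ep^A)$. We have $M_j'(y)\ge\gamma m_je^{-\gamma|y|}$ and $0\le M_j^{(k)}\le\gamma^{k-1}M_j'$. Integrating by parts $k$ times against the Gaussian density gives
\[
\big|\EE[e^{2\pi ilM_j(Z_j)/\ep}\mid h']\big|\le C_k\big(\ep/(|l|m_j)\big)^k,\qquad l\in\ZZ\setminus\{0\}.
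\]
Take $k$ large and sum over $l$ and $j$.
\end{proof}

\begin{lem}\label{lem:compare}
Let $X$ be a $[0,1]$-valued function of configurations, let $p>1$, and let $A>0$. With constants independent of $X$:
\begin{itemize}
\item[(a)] in any environment, $\EE X(\cC(B_0))\preceq(\EE_tX^p)^{1/p}+e^{-At}$;
\item[(b)] for a fixed remote ball $B$ in the cone, $\EE_tX\preceq(\EE X(\cC(B)))^{1/2}+e^{-At}$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:phase} we may use ideal configurations, which depend on $h$ only through $h|_{B_{1/2}(0)}$. Adding $g$ and a bounded constant to this restriction is a Cameron--Martin shift of bounded norm. The Radon--Nikodym derivative and its inverse therefore have bounded moments of all orders. H\"older's inequality gives (a). For (b), apply the same argument given $t_B$, on the event $\{|t_B-t|\le1\}$, whose probability is a positive constant.
\end{proof}

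Thus (F2), (F5), (F6), and \eqref{eq:crude} hold for $\cC(B_0)$ under $\PP_t$ and in every environment.

\subsection{Averages of local functionals}

For $\rho\le1/2$ and $z\in B_0$ we abbreviate $B^z=B_{\rho/4}(z)$, $t_z=t_{B^z}$, and $\Theta_z=\Theta_{B^z}$.

\begin{lem}\label{lem:avg}
Work in the standard environment, and fix $p\ge2$ and $A>0$. Let $y(t,\Theta,\cC)$ be bounded, with $\EE_t[y\mid\Theta]=0$ for every $t$. Put $Y_z=y(t_z,\Theta_z,\cC(B^z))$ and $\mathsf Y=(\EE[\EE_{t_z}|y|^p])^{1/p}$, which does not depend on $z$. There is $c>0$ such that, if $\ep^c\le\rho\le\ell\le1/2$ and $S\subset B_0$ has diameter at most $\ell$, then
\[
\Big\|\int_SY_z\,dz\Big\|_p\preceq\ell\rho\log(1/\rho)\,\mathsf Y+\|y\|_\infty\ep^A .
\]
\end{lem}

\begin{proof}
The integral is $9\rho^2$ times the average, over translates of $3\rho\ZZ^2$, of the sum of $Y_z$ over the lattice points in $S$. By Lemma~\ref{lem:phase} we may use independent ideal phases in each such sum. We must then show that $\|\sum_zY_z\|_p\preceq(\ell/\rho)\log(1/\rho)\mathsf Y$. We may assume $\rho\le\ell/100$.

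\step{Step 1: one point.} Let $\rho\le r$ and $B_r(z)\subset\DD$. Let $\cF$ be generated by the fields outside $B_r(z)$ and the phases for the other lattice points. We claim that
\begin{equation}\label{eq:hyper}
\|\EE[Y_z\mid\cF]\|_p\preceq(\rho/r)\mathsf Y .
\end{equation}
Use polar coordinates around $z$, with logarithmic radius as time. The radial part of a GFF is a Brownian motion, and the angular Fourier modes are independent stationary Ornstein--Uhlenbeck processes of rates $1,2,\dots$. The fields in $B_\rho(z)$, minus their circle averages, are thus independent of $(t_z,\Theta_z)$, and their Gaussian space has maximal correlation at most $\rho/r$ with that of the fields outside $B_r(z)$.

Now let two jointly Gaussian spaces have maximal correlation $\delta\le(p-1)^{-1/2}$. Conditioning a centered function $X$ of the first on the second yields a variable of $L^p$ norm at most $\delta\sqrt{p-1}\|X\|_2$. To see this, factor the conditional expectation into two second quantizations, use the spectral gap for one, and use Nelson's hypercontractivity theorem for the other \cite[Chapters 4 and 5]{Jan}. Apply this given $(t_z,\Theta_z)$, after integrating out the phases at $z$, to obtain \eqref{eq:hyper}. For $\rho/r>(p-1)^{-1/2}$ the claim is just Jensen's inequality.

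\step{Step 2: martingale decomposition.} Group the lattice points into nested dyadic squares of sides $r=3\rho2^k\le\ell/10$. For such a square $T$, let $\widehat T$ be the concentric closed disk of radius $2r$. Let $\cF_T$ be generated by the fields outside $\widehat T$ and the phases for lattice points outside $T$. These $\sigma$-algebras decrease as $T$ grows. Write $Y_z$ as the telescoping sum of its conditional expectations along the squares containing $z$.

Let $D_T$ be the sum over $z\in T$ of the increments which end with $\EE[Y_z\mid\cF_T]$. Then $\EE[D_T\mid\cF_T]=0$, and $\|D_T\|_p\preceq(r/\rho)\mathsf Y$ by \eqref{eq:hyper}. By the Markov property, $D_T$ depends only on the fields on $\widehat T$ and the phases in $T$. So the $D_T$ of a given size split into boundedly many families, with disjoint disks, each of which is a martingale difference sequence. There are $O((\ell/r)^2)$ squares of side $r$, so Burkholder's inequality bounds the $L^p$ norm of their sum by $C(\ell/\rho)\mathsf Y$. The remaining terms at the top scale obey the same bound by \eqref{eq:hyper}. There are $O(\log(1/\rho))$ scales.
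\end{proof}

\section{Deterministic estimates}\label{sec:det}

In this section the cells are fixed and satisfy (F1). Constants may depend on two positive numbers $\Lambda$ and $\fa$, which will be chosen in Section~\ref{sec:qual}.

\subsection{Energy and oscillation}

The circle-averaging argument in the next lemma is that of \cite[Section 3.4]{GMS19}.

\begin{lem}\label{lem:apriori}
Let $B=B_r(z)$.
\begin{itemize}
\item[(a)] Suppose $\cC(B)\ne\dagger$, $W(B)\le\Lambda r^2$, and $u$ is harmonic in $B$. Then $\cE_{\frac34B}(u)\preceq(\osc_Bu)^2$ and $(\osc_{\frac12B}u)^2\preceq\cE_B(u)$.
\item[(b)] Let $u$ be harmonic in an open set $U$, and let $\lambda<1/4$. Suppose the cells meeting $U\cap B$ have diameter at most $\lambda r/100$, and $W(U\cap B_s(z))\le\Lambda s^2$ for $s\in[\lambda r,r]$. Suppose that either $B\subset U$, or $\partial B_s(z)$ meets $\partial U$ for all such $s$. Then
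\[
\osc_{U\cap\lambda B}u\le m+C(\log\lambda^{-1})^{-1/2}\osc_{U\cap B}u,
\]
where $m$ is the oscillation of $u$ over the boundary cells of $U$ meeting $U\cap B$ (zero if there are none).
\end{itemize}
\end{lem}

\begin{proof}
Let $\varphi$ be a cutoff with $\Lip\varphi\preceq1/r$, evaluated at the points $\eta(x)$. Testing the equation with $\varphi^2(u-\min u)$ gives the first bound in (a), since $\sum|d\varphi|^2\preceq W(B)/r^2$. Next, an edge $e$ lies in $E(\partial B_s(z))$ for a set of $s$ of length at most $\ell(e)$. By Cauchy--Schwarz, some $s\in(r/2,r)$ satisfies
\[
\sum_{e\in E(\partial B_s(z))}|du(e)|\preceq r^{-1}\big(W(B)\cE_B(u)\big)^{1/2}.
\]
By (F1) this bounds the oscillation on the circle, and the maximum principle gives the second bound.

For (b) with $B\subset U$, one of the dyadic annuli between radii $\lambda r$ and $r/2$ carries energy $O((\osc_Bu)^2/\log\lambda^{-1})$. Choose the circle in that annulus. In the other case, let $u_{\max}$ be the largest value at the boundary cells in question, and argue in the same way with the subharmonic function $(u-u_{\max})_+$. This function vanishes at a cell on each arc of $U\cap\partial B_s(z)$. Then repeat with $-u$.
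\end{proof}

\subsection{The homogenization error}

We identify $\CC$ with $\mathbb R^2$ and write $\cdot$ for the real inner product. For a compactly supported Lipschitz vector field $F$ and $a\in\CC$, define the flux and the flux defect by
\[
j_u(F)=\sum_{e=(x,y)}du(e)\int_{[\eta(x),\eta(y)]}F\cdot dz,\qquad J_a(u,F)=j_u(F)+\int u\,\dv(\overline aF)\,dz .
\]
Thus $J_a(u,\cdot)$ is the current of $u$ minus $a\nabla u$. If $u$ is harmonic near the support of a smooth function $\varphi$, then $j_u(\nabla\varphi)=\sum du\,d\varphi=0$. So for real $a$,
\begin{equation}\label{eq:weak}
a\int u\,\Delta\varphi\,dz=J_a(u,\nabla\varphi).
\end{equation}
For a ball $B$ of radius $r$, with the sum in $j_u$ taken over $E(B)$, let
\[
\fe_a(B)=\sup\big\{|J_a(u,F)|:\ u\text{ harmonic in }B,\ \osc_Bu\le1,\ \operatorname{supp}F\subset\tfrac12B,\ \Lip F\le r^{-2}\big\}.
\]
Set $\fe_a(B)=\infty$ if $\cC(B)=\dagger$, and abbreviate $\fe=\fe_\fa$ and $J=J_\fa$. The quantity $\fe_a(B)$ is a rotation invariant function of $\cC(B)$, and $|\fe_a-\fe_{a'}|\preceq|a-a'|$. Under the hypotheses of Lemma~\ref{lem:apriori}(a), Cauchy--Schwarz gives $\fe_a(B)\preceq1+|a|$.

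Whenever we compare different balls, the nearby cells will be much smaller than the balls, so it does not matter which edge set is used in $j_u$. Let $u$ be harmonic in balls $B_i$ of radii $r_i$. Let $\psi_i$ be a partition of unity on the support of $F$, with $\operatorname{supp}\psi_i\subset\frac12B_i$ and $\Lip\psi_i\preceq1/r_i$. Then
\begin{equation}\label{eq:cover}
|J_a(u,F)|\preceq\sum_i\fe_a(B_i)\,r_i\Big(\sup_{B_i}|F|+r_i\Lip(F|_{B_i})\Big)\osc_{B_i}u .
\end{equation}
In particular, $\fe_a(B)$ is controlled by its values on boundedly many grid balls in $B$ of comparable radius. Similarly, $W(U)\le\sum_iW(\frac12B_i)$ if the balls $\frac14B_i$ cover $U$.

\begin{defn}
Let $\kappa\le1/100$. A ball $B$ of radius $r$ is \emph{$\kappa$-regular} if $\cC(B)\neq\dagger$, the cells meeting $B$ have diameter at most $\kappa^2r$, and $W(B\cap B')\le\Lambda r'^2$ for every ball $B'$ of radius $r'\ge\kappa r$. It is \emph{$\kappa$-good} if in addition $\fe(B')\le\kappa$ for every such $B'\subset B$.
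\end{defn}

A ball of radius $\vartheta r$ inside a $\kappa$-good ball of radius $r$ is $(\kappa/\vartheta)$-good. For an open set $O$, let $\Phi_O:V(O)\to\CC$ be harmonic in $O$ and equal to $\eta(x)$ at the boundary cells.

\subsection{Regularity on good balls}

\begin{lem}\label{lem:compact}
For each $\delta>0$ there is $\kappa>0$ such that the following holds if $B=B_r(z)$ is $\kappa$-good. Each $u$ harmonic in $B$ is within $\delta\osc_Bu$ of a continuum harmonic function on $\frac34B$. Also, $|\Phi_B(w)-w|\le\delta r$ on $B$.
\end{lem}

\begin{proof}
Rescale $B$ to a fixed ball, and consider a sequence of configurations with $\kappa\to0$. By Lemma~\ref{lem:apriori}(b), uniformly bounded harmonic functions are asymptotically equicontinuous in the interior, and the functions $\Phi_B$ are so up to the boundary. By \eqref{eq:weak}, applied in small balls, every subsequential limit is harmonic. A failure of either assertion along such a sequence is therefore impossible.
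\end{proof}

\begin{lem}\label{lem:holder}
For each $\xi<1$ there is $\kappa>0$ such that the following holds. Suppose $B_s(z)$ is $\kappa$-good for all $s\in[s_0,r]$.
\begin{itemize}
\item[(a)] If $u$ is harmonic in $B_r(z)$, then $\osc_{B_{s_0}(z)}u\preceq(s_0/r)^\xi\osc_{B_r(z)}u$.
\item[(b)] If $D$ and $f$ are smooth, $z\in\partial D$, and $r$ is a small constant depending on $D$, then $\osc_{D\cap B_{s_0}(z)}\ff^\ep\preceq s_0^\xi$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $\lambda$ small and then $\kappa$ small. Lemma~\ref{lem:compact} gives $\osc_{\lambda B}u\le C\lambda\osc_Bu\le\lambda^\xi\osc_Bu$ on each $\kappa$-good ball $B$. Iteration proves (a).

For (b), put $O(s)=\osc_{D\cap B_s(z)}\ff^\ep$, and let $m\preceq s$ be the oscillation over the boundary cells meeting $B_s(z)$. Let $\kappa$, $s$, and $m/O(s)$ tend to zero, and rescale. The preceding compactness argument gives a limit which is harmonic in a half-disk, and constant and continuous on the diameter. By reflection, $O(\lambda s)\le C\lambda O(s)$ once these three numbers are small enough. If instead $m/O(s)$ is bounded below, then $O(s)\preceq s$. In all cases $O(\lambda s)\le\frac12\lambda^\xi O(s)+C's$, and we iterate.
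\end{proof}

\begin{lem}\label{lem:affine}
There are constants $\lambda_0,\vartheta_0>0$ with the following property. Let $r_k=\lambda_0^kr_0$. Suppose $B_{r_k}(z)$ is $\kappa_k$-good for $0\le k<n$, with $\vartheta:=\sum_k\kappa_k^{1/10}\le\vartheta_0$. Let $u$ be harmonic in $B_{r_0}(z)$. Let $r_kX_k$ be the uniform distance from $u$ to the affine functions on $B_{r_k}(z)$, and let $p_k$ be the gradient of a closest affine function. Then
\[
\max_{k\le n}\big(X_k+|p_k-p_0|\big)\preceq X_0+\vartheta|p_0| .
\]
\end{lem}

\begin{proof}
Let $B$ be $\kappa$-good with radius $r$, and let $u_\sigma$ be the mollification of $u$ at scale $\sigma=\kappa^{1/5}r$. On $\frac14B$, \eqref{eq:weak} gives $|\Delta u_\sigma|\preceq\kappa r^2\sigma^{-4}\osc_Bu$. Lemma~\ref{lem:holder}(a) with $\xi=1/2$ gives $|u-u_\sigma|\preceq\kappa^{1/10}\osc_Bu$ there. So $u$ is within $C\kappa^{1/10}\osc_Bu$ of a harmonic function on $\frac14B$. Taylor expansion of that function shows that, for $\lambda_0$ small,
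\[
X_{k+1}\le\tfrac12X_k+C\kappa_k^{1/10}(X_k+|p_k|).
\]
Also $|p_{k+1}-p_k|\preceq X_k$. Summing gives $\sum_kX_k\preceq X_0+\vartheta\max_k(X_k+|p_k|)$, and the lemma follows if $\vartheta_0$ is small.
\end{proof}

\section{The effective conductivity}\label{sec:qual}

The goal of this section is to choose $\Lambda$ and $\fa$ so that $B_0$ is good with superpolynomially high probability. We work in the standard environment, and use Lemma~\ref{lem:phase} to pass between true and ideal configurations. We will repeatedly use the following Gaussian bound. Given $A$, if $\delta$ is small and $B$ has radius at least $\ep^\delta/100$, then $\PP[t_B<t/2]\preceq\ep^{A+1}$.

\subsection{Ellipticity}

\begin{lem}\label{lem:ell}
There is $\Lambda_0=\Lambda_0(\gamma)$ such that $\cC(B_0)\ne\dagger$ and $W(\frac12B_0)\le\Lambda_0$ with superpolynomially high $\PP_t$-probability.
\end{lem}

\begin{proof}
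Fix $A$ and let $\rho=\ep^\delta$ with $\delta$ small. By (F2), with probability $1-O(\ep^A)$ all cells meeting $B_0$ have diameter at most $\rho^2$. In that case
\[
W(\tfrac12B_0)\preceq\rho^{-2}\int_{B_{1/7}(0)}W(B^z)\,dz .
\]
Let $X_z$ be the indicator that $\cC(B^z)=\dagger$ or $W(B^z)>\Lambda_1\rho^2$. By (F5), we can choose $\Lambda_1$ and $\alpha$, depending only on $\gamma$, so that the ideal conditional mean of $X_z$ given $(t_z,\Theta_z)$ is $O(e^{-\alpha t_z})$. Apply Lemma~\ref{lem:avg} with large $p$ to $X_z$ minus this mean, and apply Markov's inequality to the area of $\{z:t_z<t/2\}$. We get $\int X_z\,dz\le\ep^{c}$ with probability $1-O(\ep^A)$, for some $c=c(A)>0$. By \eqref{eq:crude}, $W(B^z)\preceq\ep^{-c/2}\rho^2$ for all $z$. Hence $W(\frac12B_0)\le C\Lambda_1+O(\ep^{c/2})$, with $C$ universal.
\end{proof}

From now on $\Lambda$ is a large universal multiple of $\Lambda_0$. Covering by grid balls and using (F2), we see that for each fixed $\kappa$, the ball $B_0$ is $\kappa$-regular with superpolynomially high probability.

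\subsection{Construction of the constant}

\begin{prop}\label{prop:qual}
There is $\fa\in(0,\infty)$ such that $\fe_\fa(B_0)\to0$ in $\PP_t$-probability as $t\to\infty$.
\end{prop}

\begin{proof}
For a ball or square $O$, let $\nu(O)=M\wedge\big(\cE_O(\Phi_O)/(2\area O)\big)$, where $M$ is a large multiple of $\Lambda$. When $\nu$ is regarded as a function of a configuration, give it the value $M$ on $\dagger$.

\step{Step 1: a random constant.} Every sequence $t\to\infty$ has a subsequence along which, almost surely, $B_0$ is $\kappa$-regular with $\kappa\to0$, and the convergence in (F6) holds for any prescribed countable family of balls and squares. We include $B_0$ and the rational balls in this family. Fix such a realization. By Lemma~\ref{lem:apriori}(b) and (F6), bounded sequences of harmonic functions have locally uniform subsequential limits, and these limits are harmonic. Each harmonic polynomial is such a limit. Write $\Phi_{B_0}=(\phi_1,\phi_2)$, so that $\phi_k\to z_k$.

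By Lemma~\ref{lem:apriori}(a), the vector measure $j_u$ has mass $O(s\osc_{B_{2s}(z)}u)$ in $B_s(z)$ for each fixed $s$. Along a further subsequence, then, $j_{\phi_k}\to\ba e_k\,dz$ weakly, for a locally bounded matrix field $\ba$. Suppose $u\to v$. On $B_{2s}(z)$ the function $u-\nabla v(z)\cdot\Phi_{B_0}$ has oscillation $O(s^2)+o(1)$, so its flux has mass $O(s^3)$ in $B_s(z)$. Summing over small balls gives $j_u\to\ba\nabla v\,dz$. Therefore $\dv(\ba\nabla v)=0$ for all harmonic polynomials $v$.

Let $\phi_k(e)$ be the average of $\phi_k$ over the endpoints of $e$. For a smooth compactly supported $\varphi$,
\[
0=\sum_e\big(d\phi_1\,d(\varphi\phi_2)-d\phi_2\,d(\varphi\phi_1)\big)=\sum_ed\varphi\,\big(\phi_2(e)\,d\phi_1-\phi_1(e)\,d\phi_2\big).
\]
In the limit, $\dv(z_2\ba e_1-z_1\ba e_2)=0$. Since $\dv(\ba e_k)=0$, the matrix $\ba$ is symmetric. The choices $v=z_1z_2$ and $v=z_1^2-z_2^2$ now show that $\ba$ is scalar, and $\dv(\ba e_k)=0$ shows that it is a constant $a$. By compactness of the functions $u$ and $F$ in the definition, $\fe_a(B_0)\to0$.

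For $O$ in our family, harmonicity gives $\cE_O(\Phi_O)=\sum_{E(O)}d\Phi_O\cdot d\eta$. Insert a cutoff vanishing near $\partial O$ and equal to $1$ at distance $\delta$ from it. By Cauchy--Schwarz this changes the sum by $O(\delta^{1/2})$. Convergence of the fluxes then gives $\nu(O)\to a$.

Since the original sequence was arbitrary, we have shown that in probability
\begin{equation}\label{eq:random}
\fe_{\nu(B_0)}(B_0)\to0,\qquad \nu(O)-\nu(B_0)\to0\quad\text{for each fixed }O\subset B_0 .
\end{equation}

\step{Step 2: the constant is deterministic.} Let $m_0(t)=\EE_t\nu(B_0)$. Taking $O$ concentric with $B_0$ in \eqref{eq:random} gives $m_0-P_sm_0\to0$ at $+\infty$, for each $s\ge1$. Any weak-$*$ limit of translates $m_0(t_n+\cdot)$, with $t_n\to\infty$, is thus bounded and fixed by all of these $P_s$. So it is constant. Since $P_1$ turns weak-$*$ convergence into locally uniform convergence,
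\begin{equation}\label{eq:slow}
m_0(t+v)-m_0(t)\to0\quad\text{as $t\to\infty$, locally uniformly in }v .
\end{equation}
By rotation invariance, $\EE_t[\nu(B_0)\mid\Theta]=m_0(t)$. Fix $\rho$. By \eqref{eq:random}, $\nu(B_0)$ is asymptotic in $L^2$ to the average of $\nu(B^z)$ over $z\in\frac12B_0$. By Lemma~\ref{lem:avg} and \eqref{eq:slow}, this average is within $O(\rho\log\rho^{-1})+o(1)$ of $m_0(t)$. Sending $\rho\to0$ gives $\nu(B_0)-m_0(t)\to0$ in probability.

\step{Step 3: the constant converges.} Let $S$ be the square of side $1/8$ centered at $0$, let $S_1,\dots,S_4$ be its quarters, and put $m_1(t)=\EE_t\nu(S)$. Then $m_1-m_0\to0$. Glue the functions $\Phi_{S_i}$, using the value $\eta(x)$ at cells contained in no $S_i$. This gives
\[
\cE_S(\Phi_S)\le\sum_i\cE_{S_i}(\Phi_{S_i})+W\Big(\bigcup_i\partial S_i\Big).
\]
With polynomially high probability the last term is polynomially small, by (F2) and \eqref{eq:crude}, and the truncation in $\nu$ has no effect, by Lemma~\ref{lem:ell}. Hence $m_1(t)\le P_{\log2}m_1(t)+Ce^{-ct}$ for some $c>0$.

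Run the Gaussian random walk with kernel $P_{\log2}$ from $t$ until it falls below $T$. Its drift is negative, so the expected number of visits to any unit interval is bounded, and the overshoot is tight uniformly in $t>T$. Optional stopping and \eqref{eq:slow} give $\limsup_{t\to\infty}m_1(t)\le m_1(T)+o(1)$ as $T\to\infty$. So $m_1$ has a limit $\fa$. It is positive by the second bound of Lemma~\ref{lem:apriori}(a), applied to $\Phi_S$. Now use \eqref{eq:random}.
\end{proof}

\begin{lem}\label{lem:good}
For each fixed $\kappa$, the ball $B_0$ is $\kappa$-good with superpolynomially high $\PP_t$-probability.
\end{lem}

\begin{proof}
By covering, it suffices to show for each $\kappa$ that $\fe(B_0)\le\kappa$ with superpolynomially high probability. Fix $A$ and let $\rho=\ep^\delta$ with $\delta$ small. By Lemma~\ref{lem:ell} and a union bound over grid balls, with probability $1-O(\ep^A)$ the hypotheses of Lemma~\ref{lem:apriori}(a) hold for $B_0$, and for $B^z$ and $2B^z$ for all $z\in B_{1/7}(0)$. In particular $\fe(B^z)\preceq1$.

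Fix a smooth radial bump $\psi$ of integral $1$ supported in $\frac12B_0$, and let $\psi_z=\rho^{-2}\psi((\cdot-z)/\rho)$. For $u$ and $F$ as in the definition of $\fe(B_0)$,
\[
|J(u,F)|\le\int|J(u,\psi_zF)|\,dz\preceq\int_{B_{1/7}(0)}\fe(B^z)\rho^{-1}\cE_{2B^z}(u)^{1/2}dz\preceq\Big(\int_{B_{1/7}(0)}(\fe(B^z)\wedge1)^2dz\Big)^{1/2}.
\]
In the last step we used $\int\rho^{-2}\cE_{2B^z}(u)\,dz\preceq\cE_{\frac34B_0}(u)\preceq1$. By Proposition~\ref{prop:qual}, the ideal conditional mean of the last integrand tends to zero uniformly on $\{t_z\ge t/2\}$. As in the proof of Lemma~\ref{lem:ell}, Lemma~\ref{lem:avg} shows that the integral is $o(1)$ with probability $1-O(\ep^A)$.
\end{proof}

\section{Moment bounds by renormalization}\label{sec:renorm}

Call $(p,b)$ \emph{admissible} if $p\ge2$, $0<b<\omega$, and $\Psi(pb)<p$. In this section we prove the following estimate, from which the upper bounds in our main results follow.

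\begin{thm}\label{thm:moment}
If $(p,b)$ is admissible, then $\EE_t[(\fe(B_0)\wedge1)^p]\preceq e^{-pbt}$. Moreover, for each $A$ there is $c>0$ such that $B_0$ is $e^{-ct}$-good with $\PP_t$-probability $1-O(e^{-At})$.
\end{thm}

\subsection{The two-scale expansion}

For $B=B_r(z)$, let $\psi_B=(4r)^{-2}\psi((\cdot-z)/4r)$, with $\psi$ as above. Define real $2\times2$ matrices $\mathbf f_B$ and $\mathbf g_B$ by
\[
k\cdot\mathbf f_Bl=j_{l\cdot\Phi_B}(\psi_Bk),\qquad k\cdot\mathbf g_Bl=-\int(l\cdot\Phi_B)\dv(\psi_Bk)\,dz\qquad(k,l\in\mathbb R^2).
\]
Then $|\mathbf g_B-I|\preceq r^{-1}\sup_B|\Phi_B-\mathrm{id}|$. By Lemma~\ref{lem:compact} we can fix $\kappa_0$ so that $|\mathbf g_B-I|\le1/2$ on $\kappa_0$-good balls. On such balls, define the coarse-grained conductivity $\ba_B=\mathbf f_B\mathbf g_B^{-1}$ and put $\widehat\fe_a(B)=\fe_a(B)$. Then
\begin{equation}\label{eq:defa}
J_a(l\cdot\Phi_B,\psi_Bk)=k\cdot(\ba_B-a)\mathbf g_Bl .
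\end{equation}
On other balls, put $\ba_B=\fa$ and $\widehat\fe_a(B)=|a-\fa|$. In all cases
\begin{equation}\label{eq:hat}
|\ba_B-a|\preceq\widehat\fe_a(B),\qquad|\widehat\fe_a(B)-\widehat\fe_{a'}(B)|\preceq|a-a'|,\qquad\widehat\fe_\fa(B)\le1 .
\end{equation}

\begin{lem}\label{lem:twoscale}
For each small $\rho$ there is $\kappa>0$, locally uniform in $\rho$, such that the following holds if $B_0$ is $\kappa$-good. For all $a\in\CC$, with integrals over $B_{1/7}(0)$ and constants independent of $\rho$,
\begin{align}
\widehat\fe_a(B_0)&\preceq\sup_G\Big|\int G(z)\cdot(\ba_{B^z}-a)\,dz\Big|+\rho\int\widehat\fe_a(B^z)\,dz,\label{eq:ts1}\\
\Big|\ba_{B_0}-\int\psi(z)\ba_{B^z}\,dz\Big|&\preceq\rho\int\widehat\fe_a(B^z)\,dz .\label{eq:ts2}
\end{align}
The supremum is over matrix fields with $\|G\|_\infty+\Lip G\le1$.
\end{lem}

\begin{proof}
Let $u$ and $F$ be as in the definition of $\fe_a(B_0)$. Choose $\kappa$ so small that each $B^z$ is $\kappa_0$-good, and Lemma~\ref{lem:compact} gives a harmonic $v$ with $|u-v|\le\rho^2$ on $\frac34B_0$, as well as $|\Phi_B-\mathrm{id}|\le\rho^2$ for $B=B_0$ and $B=B^z$. Then $\osc_{B^z}u\preceq\rho$ and $\osc_{B^z}(u-\nabla v(z)\cdot\Phi_{B^z})\preceq\rho^2$.

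Write $J_a(u,F)=\int J_a(u,\psi_zF)\,dz$. We make three replacements in the integrand. First replace $F$ by the constant $F(z)$; here $\Lip(\psi_z(F-F(z)))\preceq\rho^{-2}$. Next replace $u$ by $\nabla v(z)\cdot\Phi_{B^z}$; here $\Lip(\psi_zF(z))\preceq\rho^{-3}$. Finally apply \eqref{eq:defa} and replace $\mathbf g_{B^z}=I+O(\rho)$ by $I$. Each replacement costs $O(\rho\,\fe_a(B^z))$. Thus
\[
J_a(u,F)=\int F(z)\cdot(\ba_{B^z}-a)\nabla v(z)\,dz+O\Big(\rho\int\fe_a(B^z)\,dz\Big).
\]
This gives \eqref{eq:ts1}. For \eqref{eq:ts2}, take $u=l\cdot\Phi_{B_0}$, $v(z)=l\cdot z$, and $F=\psi k$, and use \eqref{eq:defa}, \eqref{eq:hat}, and $\mathbf g_{B_0}=I+O(\rho^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:moment}}

The idea is that averaging $\ba_{B^z}$ over $z$ gains a factor $\rho$, up to logarithms, while passing from $t$ to $t_z$ loses only $\rho^{-\Psi(pb)/p}$. The mean of $\ba_{B^z}$ must be controlled separately, and this is where $\omega$ enters.

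\step{Step 0: setup.} Every real-linear map of $\CC$ has the form $l\mapsto a^+l+a^-\overline l$. A rotation by $\phi$ fixes $a^+$ and multiplies $a^-$ by $e^{2i\phi}$. So there are bounded functions $m,n:\mathbb R\to\CC$ with
\[
\EE_t[\ba_{B_0}\mid\Theta]\,l=m(t)\,l+n(t)\,e^{2i\Theta/\chi}\,\overline l .
\]
Let $\sigma=\Psi(pb)/p$. Then $\Psi(b)\le\sigma<1$ by convexity, and $\Psi(b)<2/\chi^2$. For $\delta>0$, define
\[
N(t)=\big(\EE_t\,\widehat\fe_{m(t)}(B_0)^p\big)^{1/p}+\sup_{|v|\le1}|m(t+v)-m(t)|,\qquad w(t)=e^{-bt}+\delta,\qquad K=\sup_{t\in\mathbb R}\frac{N(t)}{w(t)} .
\]
Since $N$ is bounded, $K<\infty$. We will bound $K$ independently of $\delta$.

Let $\rho=e^{-s}$ with $s$ large. Implicit constants below do not depend on $s$, $t$, or $\delta$. We write $C_s$ for constants which may depend on $s$, locally boundedly. For fixed $s$, the exceptional events in Lemmas~\ref{lem:phase}, \ref{lem:avg}, and \ref{lem:good} contribute at most $C_se^{-bt}$ to all the expectations and norms below. (For bounded or negative $t$ this is trivial, since all variables are bounded.)

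We have $|n|\preceq Kw$ by \eqref{eq:hat}, and $|m(t')-m(t)|\preceq K(1+|t'-t|)(w(t)+w(t'))$. Hence \eqref{eq:Psi} and \eqref{eq:hat} give
\begin{equation}\label{eq:sub}
\EE\,\widehat\fe_{m(t)}(B^z)\preceq\big(Kse^{s\Psi(b)}+C_s\big)w(t),\qquad
\big\|\widehat\fe_{m(t)}(B^z)\big\|_p\preceq\big(Kse^{s\sigma}+C_s\big)w(t).
\end{equation}

\step{Step 1: the mean.} We claim that for each $\vartheta>0$ there is $C_\vartheta$ such that
\begin{equation}\label{eq:mean}
|n(t)|+\sup_{|v|\le1}|m(t+v)-m(t)|\le(\vartheta K+C_\vartheta)\,w(t).
\end{equation}
Apply \eqref{eq:ts2} with $a=m(t)$. Take the expectation of the $a^+$ part, and the expectation of $e^{-2i\Theta/\chi}$ times the $a^-$ part. The variable $\Theta_z-\Theta$ is Gaussian with variance $s$ and is independent of $t_z$. Therefore
\begin{equation}\label{eq:rec}
|m-P_sm|+\big|n-e^{-2s/\chi^2}P_sn\big|\preceq\big(Kse^{-s(1-\Psi(b))}+C_s\big)w .
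\end{equation}
Since $e^{-2s/\chi^2}|P_sn|\preceq Ke^{-s(2/\chi^2-\Psi(b))}w$, a large choice of $s$ proves the claim for $n$.

For $m$, let $\overline m=\int_s^{s+1}P_{s'}m\,ds'$ and $g=P_{s+1}m-P_sm$. Then $|m-\overline m|$ and $|g|$ obey the bound in \eqref{eq:rec}, with a larger $C_s$. Also $\frac{\gamma^2}2\overline m''-\gamma Q\overline m'=g$, and $\overline m'$ is bounded. Solving this equation gives
\[
\overline m'(t)=-\frac2{\gamma^2}\int_t^\infty e^{-2Q(v-t)/\gamma}g(v)\,dv .
\]
As $w$ is decreasing, $|\overline m'|$ obeys the same bound. Taking $s$ large proves \eqref{eq:mean}.

\step{Step 2: the fluctuations.} We now choose $s$ afresh. Write $\ba_{B^z}-m(t)=Y_z+Y_z'$, where
\[
Y'_zl=(m(t_z)-m(t))\,l+n(t_z)\,e^{2i\Theta_z/\chi}\,\overline l .
\]
By \eqref{eq:mean}, $\|Y_z'\|_p\le C_s(\vartheta K+C_\vartheta)w(t)$. The variable $Y_z$ is of the kind treated in Lemma~\ref{lem:avg}, with $\mathsf Y\preceq\|N(t_z)\|_p\preceq Ke^{s\sigma}w(t)$.

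Approximate $G$ by its averages over dyadic squares. This gives, with $\ell$ dyadic and $S$ running over the dyadic squares of side $\ell$,
\[
\sup_G\Big|\int G\cdot Y_z\,dz\Big|\preceq\sum_{\rho\le\ell\le1/4}\ell\sum_S\Big|\int_{S\cap B_{1/7}(0)}Y_z\,dz\Big|+\rho\int|Y_z|\,dz .
\]
By Lemma~\ref{lem:avg}, the right side has $L^p$ norm $O(s^2\rho\mathsf Y)+C_sw(t)$. Combining this with \eqref{eq:ts1}, \eqref{eq:sub}, and \eqref{eq:mean}, we obtain
\[
K\le Cs^2e^{-s(1-\sigma)}K+C_s(\vartheta K+C_\vartheta).
\]
Choose $s$ large and then $\vartheta$ small. The terms containing $K$ on the right can then be absorbed, so $K$ is bounded independently of $\delta$.

\step{Step 3: conclusion.} Letting $\delta\to0$ gives $N(t)\preceq e^{-bt}$. By Proposition~\ref{prop:qual} and \eqref{eq:hat}, $m(t)\to\fa$. Summing the increments of $m$ gives $|m(t)-\fa|\preceq e^{-bt}$. So $\EE_t\widehat\fe_\fa(B_0)^p\preceq e^{-pbt}$, and Lemma~\ref{lem:good} yields the first assertion.

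For the second, choose an admissible pair with $pb=4A$, which is possible for large $p$. There are $O(e^{2ct})$ relevant grid balls $B$ of radius at least $e^{-ct}/100$. If $c$ is small, they all have $t_B\ge t/2$ with probability $1-O(e^{-At})$. Markov's inequality gives $\PP[\fe(B)>e^{-2ct},\,t_B\ge t/2]\preceq e^{2pct-2At}$. A union bound, together with \eqref{eq:cover}, Lemma~\ref{lem:ell}, and (F2), completes the proof. \qed

\section{Proofs of the upper bounds}\label{sec:upper}

We return to the quantum cone. For a remote ball $B$ of radius $r$, the logarithmic singularity only increases $t_B$, so $\EE e^{-xt_B}\preceq\ep^xr^{-\Psi(x)}$ for $x>0$. Admissibility is an open condition. So Lemma~\ref{lem:compare}(a), applied given $t_B$, together with Theorem~\ref{thm:moment} and Lemma~\ref{lem:good}, shows that
\begin{equation}\label{eq:cone}
\EE[(\fe(B)\wedge1)^p]\preceq\ep^{pb}r^{-\Psi(pb)},\qquad\PP[B\text{ is not $\kappa$-good}]\preceq\ep^xr^{-\Psi(x)}
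\end{equation}
for admissible $(p,b)$ and fixed $\kappa,x>0$. The second bound also holds for the failure of the rescaled event of Lemma~\ref{lem:ell}.

\subsection{A global regularity event}

\begin{prop}\label{prop:global}
Fix $\rho_0<1$, $q<q_*$, and $0<c<1\wedge(\omega/q_*)$. With polynomially high probability, each ball $B\subset B_{\rho_0}(0)$ of radius $r\ge\ep^q$ satisfies $\fe(B)\preceq(\ep^q/r)^c$ and is $(\ep^{q'}/r)^{c/3}$-good, for some $q'\in(q,q_*)$.
\end{prop}

\begin{proof}
Take $q<q'<q''<q_*$ and put $\delta=\ep^{q''}$. The pair $b=cq_*$, $p=(2Q+4)/c$ is admissible, because $pb=2/\gamma$ and $\Psi(2/\gamma)=2Q+2<p$. By \eqref{eq:cone}, the expected number of remote grid balls of a given radius $r>\delta$ with $\fe(B)>(\delta/r)^c$ is at most a constant times
\[
r^{-2}(r/\delta)^{2Q+4}\ep^{2/\gamma}r^{-2Q-2}=(\ep^{q_*}/\delta)^{2Q+4}.
\]
Taking $x=2/\gamma$ gives the same bound for the failures of Lemma~\ref{lem:ell}. So with polynomially high probability no such failure occurs at any radius. We may also assume that all cells have diameter at most $\delta/100$, and that \eqref{eq:crude} holds with $\ep^{-\zeta}\delta\le\ep^{q'}$.

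Now let $B$ be any ball of radius $r\ge\ep^{q'}$. Cover it by the ball $B^*=B_{C\delta}(0)$ and by remote grid balls $B_i$, with bounded overlap and radii $r_i$ comparable to $r\wedge\dist(B_i,0)$. Since $W(2B^*)\preceq\ep^{-\zeta}\delta^2=o(r^2)$, we get $W(B)\le\Lambda r^2$.

To bound $\fe(B)$, use \eqref{eq:cover} for the $B_i$. For $B^*$, use Cauchy--Schwarz and the energy bound of Lemma~\ref{lem:apriori}(a), whose constant is now $O(\ep^{-\zeta})$. The result is
\[
\fe(B)\preceq\sum_i\frac{r_i}r\Big(\frac\delta{r_i}\Big)^c+\frac{\ep^{-\zeta}\delta}r\preceq\Big(\frac{\ep^{q'}}r\Big)^c,
\]
where we used $c<1$. Applying these bounds to smaller balls, in a slightly larger region than $B_{\rho_0}(0)$, gives the goodness assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
On the event of Proposition~\ref{prop:global}, apply Lemma~\ref{lem:affine} between the radii $r$ and $s$. The sum $\vartheta$ is geometric and tends to $0$ with $\ep$. Finally, $X_0+|p_0|\preceq r^{-1}\osc_{B_r(z)}u$.
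\end{proof}

In the rest of this section $u=\ff^\ep$, $d(z)=\dist(z,\partial D)$, and $\delta=\ep^q$ with $q<q_*$. We work on the event of Proposition~\ref{prop:global}, with a slightly larger $q$, so that it covers all radii of order $\delta$.

\subsection{Uniform estimates}

Let $D$ and $f$ be smooth. Then $\ff$ is smooth up to $\partial D$, and we extend it smoothly to $\CC$. Lemma~\ref{lem:holder} shows that for each fixed $\xi<1$,
\begin{equation}\label{eq:hol}
\osc_{D\cap B_r(z)}u\preceq r^\xi\qquad(z\in\overline D,\ r\ge\delta).
\end{equation}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:edge}]
The bound on the edges follows from \eqref{eq:hol} with $r$ of order $\delta$, and (F2).

For the uniform error, take $\xi\in(c,1)$, with $c$ as in Proposition~\ref{prop:global}. By \eqref{eq:hol}, $|u-\ff|\preceq\delta^\xi$ where $d\le10\delta$. Suppose $d(z)>10\delta$. Let $G$ be the Green's function of $D$ with pole at $z$, with its singularity mollified radially at scale $\delta$. Let $\varphi$ be a smooth cutoff which vanishes on $\{d\le2\delta\}$ and equals $1$ on $\{d\ge4\delta\}$. In a smooth domain,
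\[
|\nabla G(w)|\preceq k(w):=\frac1{|w-z|\vee\delta}\wedge\frac{d(z)}{|w-z|^2},\qquad G(w)\preceq\frac{d(z)d(w)}{|w-z|^2}.
\]
Hence $\Delta(\varphi G)$ is minus the mollifier at $z$, plus a function of bounded $L^1$ norm supported in $\{2\delta\le d\le4\delta\}$. By \eqref{eq:weak} and \eqref{eq:hol},
\[
|u(z)-\ff(z)|\preceq\delta^\xi+|J(u,\nabla(\varphi G))| .
\]
Apply \eqref{eq:cover} with balls $B_i=B_{r_i}(w_i)$ of bounded overlap, where $r_i$ is comparable to $d(w_i)\wedge(|w_i-z|\vee\delta)$. We have $\fe(B_i)\osc_{B_i}u\preceq(\delta/r_i)^cr_i^\xi\preceq\delta^c$. For each dyadic radius, the balls of that radius lie either near $z$ or along $\partial D$, and $\sum r_ik(w_i)\preceq1$ over them. So $|u(z)-\ff(z)|\preceq\delta^c\log\delta^{-1}$. Finally, $qc$ can be taken arbitrarily close to $q_*\wedge\omega$.
\end{proof}

\subsection{Dirichlet energy}

\begin{proof}[Proof of \eqref{eq:upper}]
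Fix $b<\theta\wedge\omega$, so that $(2,b)$ is admissible. Note that $\theta<2q_*$ and $\theta<1/2$. Choose $\xi<1$ and $q<q_*$ so that $\xi>\max\{b,\Psi(2b)/2\}$ and $q(1+\xi)>b$. Fix $\kappa$ small. A boundary layer of width $\delta$ would cost too much, so we use a layer of random width.

\step{Step 1: the boundary layer.} Let $\mathfrak B$ be the set of grid balls of radius at most $\delta$ which meet $\partial D$, and which are not remote, or are not $\kappa$-good, or have radius at most $\ep$. There are $O(1/r)$ grid balls of radius $r$ meeting $\partial D$, and $O(1)$ of them are not remote. Writing $r_B$ for the radius of $B$, \eqref{eq:cone} gives
\begin{equation}\label{eq:bad}
\EE\sum_{B\in\mathfrak B}r_B^{1+\xi}\preceq\delta^{1+\xi}+\ep^\xi+\sum_{r\text{ dyadic},\,r\le1}r^{\xi-\Psi(b)}\ep^b\preceq\ep^b .
\end{equation}
Define the $1$-Lipschitz function
\[
\varrho(z)=\min\Big\{|z|\vee2\delta,\ \ d(z)\vee\sup_{B_r(w)\in\mathfrak B}(2r-|z-w|)\Big\}.
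\]
If $r\ge2\varrho(z)$ and $r$ is at most a small constant, then $B_r(z)$ is $C\kappa$-good. Indeed, either $r$ is at least of order $\delta$, or this ball lies in a grid ball of comparable radius which meets $\partial D$ and is not in $\mathfrak B$. In particular, each cell is much smaller than the values of $\varrho$ on it.

Take balls $B_i$ with centers $z_i\in\overline D$ and radii $r_i=\varrho(z_i)/10$, with bounded overlap, such that the $\frac14B_i$ cover $\overline D$. Let $\psi_i$ be a partition of unity as in \eqref{eq:cover}. Call $i$ \emph{inner} if $d(z_i)\ge\varrho(z_i)/2$ and \emph{outer} otherwise. Then
\begin{equation}\label{eq:outer}
\sum_{i\text{ outer}}r_i^{1+\xi}\preceq\int_{\partial D}\varrho^\xi\,|dz|\preceq\sum_{B\in\mathfrak B}r_B^{1+\xi}.
\end{equation}
Use Lemma~\ref{lem:holder}(b) at the boundary point nearest to $z_i$, or \eqref{eq:hol} when $r_i$ is at least of order $\delta$. This gives $\osc_{D\cap2B_i}u\preceq r_i^\xi$ for all $i$. For outer $i$ it also gives $|u-\ff|\preceq r_i^\xi$ on $D\cap2B_i$.

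\step{Step 2: an identity for the energy.} Let $g=u$ at the boundary cells, and $g(x)=\ff(\eta(x))$ at the other cells. Then $|dg(e)|\preceq\ell(e)$ and $\cE_D(u)=\sum du\,dg$. For outer $i$, test the equation for $u$ with $u-g$ times the square of a cutoff for $B_i$. Since $W(2B_i)\preceq r_i^2$, this gives $\cE_{D\cap B_i}(u)\preceq r_i^{2\xi}$.

Let $\varphi=\sum_{i\text{ inner}}\psi_i$. The difference between $dg(e)$ and the integral of $\varphi\nabla\ff$ along $e$ is $O(\ell(e))$. It vanishes unless $e\in E(D\cap B_i)$ for some outer $i$. By Cauchy--Schwarz in each outer ball,
\[
\cE_D(u)=j_u(\varphi\nabla\ff)+O\Big(\sum_{i\text{ outer}}r_i^{1+\xi}\Big).
\]
Since $\ff$ is harmonic,
\[
j_u(\varphi\nabla\ff)=J(u,\varphi\nabla\ff)+\fa\int\varphi|\nabla\ff|^2\,dz-\fa\int(u-\ff)\nabla\varphi\cdot\nabla\ff\,dz .
\]
In $D$, both $\nabla\varphi$ and $1-\varphi$ are supported in the outer balls. Therefore
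\begin{equation}\label{eq:identity}
\cE_D(u)-\fa\int_D|\nabla\ff|^2\,dz=J(u,\varphi\nabla\ff)+O\Big(\sum_{i\text{ outer}}r_i^{1+\xi}\Big).
\end{equation}

\step{Step 3: the inner balls.} We have $|J(u,\varphi\nabla\ff)|\preceq\sum_{i\text{ inner}}\fe(B_i)r_i^{1+\xi}$. The boundedly many inner balls with $|z_i|\le2\delta$ contribute $O(\delta^{1+\xi})$. For each of the others, $\fe(B_i)$ is controlled by boundedly many remote grid balls $B$ with $\fe(B)\preceq1$, whose radius is comparable to $r_i$ and to their distance from $\partial D\cup\{0\}$. The family of all grid balls with this last property is deterministic and has $O(1/r)$ members of radius $r$. By \eqref{eq:cone} with $p=2$, summing over the remote balls of this family,
\[
\EE\sum_B(\fe(B)\wedge1)r_B^{1+\xi}\preceq\sum_{r\text{ dyadic},\,r\le1}r^{\xi-\Psi(2b)/2}\ep^b\preceq\ep^b .
\]
Together with \eqref{eq:bad} and \eqref{eq:outer}, this shows that on our event the absolute value of \eqref{eq:identity} is bounded by a variable of mean $O(\ep^b)$. Markov's inequality finishes the proof.
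\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
Every small circle centered on $\partial D$ meets $\partial D$. Iterating Lemma~\ref{lem:apriori}(b) with a fixed small $\lambda$ therefore gives \eqref{eq:hol} for some $\xi\in(0,1/2)$. By the Beurling estimate we may assume that $\ff$ is also $\xi$-H\"older.

Let $\sigma$ be a small enough power of $\ep$ that $\fe(B)\le\sigma^3$ for all balls with radius of order $\sigma$. By \eqref{eq:weak}, the mollification $u_\sigma$ satisfies $|\Delta u_\sigma|\preceq\sigma$ on $\{d>4\sigma\}$. On the boundary of this set, $|u_\sigma-\ff|\preceq\sigma^\xi$. The maximum principle and \eqref{eq:hol} give $\sup_D|u-\ff|\preceq\sigma^\xi$.

Let $\varphi$ be a cutoff at scale $\sigma$ vanishing on $\{d\le4\sigma\}$. The layer $\{d\le10\sigma\}$ has area $O(\sigma)$, and its value of $W$ is $O(\sigma)$. Define $g$ as in Step 2 above, with $f$ in place of $\ff$. Then $\cE_D(u)\le\cE_D(g)\preceq1$, and by Cauchy--Schwarz
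\[
\cE_D(u)=J(u,\varphi\nabla f)-\fa\int u\,\dv(\varphi\nabla f)\,dz+O(\sigma^{1/2}).
\]
The first term is $O(\sigma)$ by \eqref{eq:cover}. Since $\|\dv(\varphi\nabla f)\|_{L^1}\preceq1$, replacing $u$ by $\ff$ in the integral costs $O(\sigma^\xi)$. What remains is $\fa\int\varphi\nabla\ff\cdot\nabla f$, which equals $\fa\int_D|\nabla\ff|^2+O(\sigma^{1/2})$.
\end{proof}

\section{Proofs of the lower bounds}\label{sec:lower}

Throughout this section $D$ and $f$ are smooth and $u=\ff^\ep$. We fix a disk $U$ with $\overline U\subset D\setminus\{0\}$ on which $|\nabla\ff|$ is bounded below. We first find many edges across which $u$ changes by a large amount, and then perturb their conductances.

\subsection{Edges near thick points}

A closed interval $I$ with $x\in I\subset(x-\ep,x+\ep)$ is \emph{free} for the cut $x$ if $\eta(I)$ shares no boundary arc with any cell other than $H_x$ and $H_{x+\ep}$. Fix $\beta\in(0,2)$ and a small $\zeta>0$, and put
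\[
r=\ep^{(1-\zeta)/(\gamma(Q+\beta))},\qquad\lambda=\ep^{M\zeta},
\]
where $M$ is a large constant. Neither $M$ nor the constants $C$ in exponents below depend on $\zeta$.

\begin{lem}\label{lem:thick}
With probability tending to $1$, the points $z\in U$ with the following two properties form a set of area at least $\lambda r^{\beta^2/2}$.
\begin{itemize}
\item[(a)] There is a cut $x$ with $H_x\cup H_{x+\ep}\subset B_r(z)$ and $|u(x+\ep)-u(x)|\ge\lambda r$, which has a free interval $I$ such that $\eta(I)$ contains a ball of radius $2\lambda r$.
\item[(b)] For all $w\in B_r(z)$, we have $|h_{\lambda^2r}(w)-h_{\lambda r}(w)|\le C\log\lambda^{-1}$ and $\mu_h(B_{\lambda^2r}(w))\ge\lambda^C\ep$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\varpi(z)=(4r)^{\beta^2/2}e^{-\beta h^0_{4r}(z)}$, which has mean $1$. Since $\beta<2$, the integral $\int_U\varpi\,dz$ converges in probability to a positive limit \cite{RV}. Fix $z\in U$ and write $B=B_r(z)$. We list some events whose probability tends to $1$, uniformly in $z$, under the law weighted by $\varpi(z)$.

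\step{Step 1: scales above $r$.} Under the weighted law, the circle average process at $z$ is a Brownian motion with drift $-\beta$ down to radius $4r$. So with probability tending to $1$,
\begin{equation}\label{eq:window}
\zeta t/2\le t_B\le3\zeta t/2,\qquad t_{B_s(z)}\ge\zeta t/2\quad\text{for all small }s\ge r .
\end{equation}
On this event $\varpi(z)\le r^{-\beta^2/2}\ep^{-C\zeta}$. This bound is polynomial in $\ep$. So by the second part of Theorem~\ref{thm:moment} and Lemma~\ref{lem:compare}(a), there is $c>0$ such that, with weighted probability tending to $1$, all of the small balls $B_{r\lambda_0^{-k}}(z)$, $k\ge0$, are $\ep^c$-good.

\step{Step 2: scales below $r$.} The weight is a function of $t_B$, so we condition on $t_B$ in the range \eqref{eq:window} and work in the rescaled environment.

We claim that with probability tending to $1$, at most $e^{2t_B}$ cells meet $B$, and each cut $x$ with $\eta(x)\in\frac12B$ has the free interval $[x-\tau,x+\tau]$, where $\tau=\ep/\lceil e^{5t_B}\rceil$. By Lemma~\ref{lem:compare}, it suffices to check this in the cone with $t_B$ replaced by $t$. There, $\DD\subset\eta([-e^{t/2},e^{t/2}])$ with probability tending to $1$. By \eqref{eq:adj} for $\cG^\tau$, the interval is free if both $L$ and $R$ go below their minima over $[x-\tau,x+\tau]$ during each of $[x-\ep,x-\tau]$ and $[x+\tau,x+\ep]$. This fails with probability $O((\tau/\ep)^{1/2})=O(e^{-5t/2})$, and a union bound proves the claim.

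Next, there is $M_0=M_0(\gamma)$ such that, almost surely for all small $\delta$, all balls of radius $\delta$ in $B_{1/2}(0)$ have mass between $\delta^{M_0}$ and $\delta^{1/M_0}$ for $h^0$, and have circle averages at most $3\log\delta^{-1}$ in absolute value \cite{RV,HMP}. For the rescaled field these bounds give (b). Combined with (F3), they also show that each $\eta([x-\tau,x+\tau])$ as above contains a ball of radius $2\lambda r$, if $M$ is large.

Finally, consider the segment of $\eta$ from $z$ until it leaves $\frac14B$. By scale invariance, it contains a ball of radius $\delta_\ep r$ with probability tending to $1$, for any deterministic $\delta_\ep\to0$.

\step{Step 3: conclusion.} The $\varpi$-weighted area of the set of $z$ for which one of these events fails has mean $o(1)$. By the upper bound on $\varpi$, the set where they all occur has area at least $\lambda r^{\beta^2/2}$ with probability tending to $1$.

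Take $z$ in this set, and suppose that the upper bound on $\sup_D|u-\ff|$ in Theorem~\ref{thm:edge} holds. Start Lemma~\ref{lem:affine} at a radius $r_0=r\lambda_0^{-n}$ comparable to a small power of $\ep$. Then $X_0$, $|p_0-\nabla\ff(z)|$, and $\vartheta$ are all $o(1)$, at a deterministic rate. So on $B$, the function $u$ is within $o(r)$ of an affine function whose slope is bounded below. Choose $\delta_\ep\ge\ep^\zeta$ tending to zero more slowly than this rate. Then $u$ oscillates by at least a constant times $\delta_\ep r$ along the segment from Step 2. That segment is covered by at most $\ep^{-3\zeta}$ consecutive cells, so some consecutive pair satisfies (a).
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:edge}]
Take $\beta$ close to $2$ and $\zeta$ small, so that the exponent of $\lambda r$ is close to $1/(\gamma(Q+2))=q_*$. The two cells in (a) share the point $\eta(x)$, so $\sup_D|u-\ff|\ge\lambda r/2$. With $f=\operatorname{Re}z$, (a) gives an edge of the Tutte embedding of length at least $\lambda r$.
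\end{proof}

\subsection{Fluctuations of the energy}

\begin{proof}[Proof of \eqref{eq:lower}]
Take $\beta=\sqrt{Q^2+4}-Q\in(0,2)$ and put $N=r^{\beta^2/2-2}$, a positive power of $1/\ep$. Since $\beta^2+2\beta Q=4$,
\[
r^2N^{1/2}=r^{1+\beta^2/4}=\ep^{(1-\zeta)\theta}.
\]
We will construct a random perturbation of $h$ which changes the law of $(h,\eta)$ by $o(1)$ in total variation, and which increases the energy by at least $\Delta:=\lambda^Cr^2N^{1/2}$ with probability tending to $1$. This implies that, uniformly in $y$,
\[
\PP[\cE_D(u)<y+\Delta]\le\PP[\cE_D(u)<y]+o(1).
\]
Since $\Delta=\ep^{\theta+O(\zeta)}$ and $\zeta$ is arbitrary, \eqref{eq:lower} follows.

\step{Step 1: the perturbation.} Take a uniformly shifted grid of open squares $\Sigma_i$ of side $r/\lambda$, and keep those meeting $U$. Let $o_i$ be independent uniform points of $\Sigma_i$ and let $O_i=B_{\lambda r}(o_i)$. Call $i$ \emph{tame} if $\eta$ stays in $\Sigma_i$ between its first and last visits to $O_i$. This does not depend on $h$.

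Let $\varphi_i$ equal $1$ on $B_{\lambda^2r}(o_i)$, vanish outside $O_i$, and be harmonic in between. Write $h=h'+\sum_{i\text{ tame}}Z_i\varphi_i$, where $Z_i=h_{\lambda^2r}(o_i)-h_{\lambda r}(o_i)$. Given $\IG$, the grid, and the $o_i$, the $Z_i$ are independent of each other and of $h'$. They have the centered Gaussian density $g$ of variance $\log\lambda^{-1}$. Let $M_i(y)=\int_{O_i}e^{\gamma y\varphi_i}d\mu_{h'}$, and define $y^+$ by $M_i(y^+)=M_i(y)+\ep$.

Let $\cF$ be generated by $\IG$, the grid, the $o_i$, $h'$, and the residues of the $M_i(Z_i)$ modulo $\ep$. Given $\cF$, the $Z_i$ are independent and discrete, with weights $w_i(y)$ proportional to $g(y)/M_i'(y)$. Moreover, $\cF$ determines the positions of all cuts except those between the first and last visits to a tame $O_i$. The latter are determined by $\cF$ and $Z_i$.

Call a tame $i$ \emph{eligible} if $|Z_i|,|Z_i^+|\le C_1\log\lambda^{-1}$, and some cut $x$ with $H_x\cup H_{x+\ep}\subset\Sigma_i$ has a free interval $I$ with $O_i\subset\eta(I)$. Here $C_1$ is a large constant. Eligibility of $i$ depends only on $\cF$ and $Z_i$. Independently for each eligible $i$, we replace $Z_i$ by $Z_i^+$ with probability $\pi=N^{-1/2}\lambda^{C_2}$.

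\step{Step 2: the cost.} For an eligible value $y$ we have $w_i(y^+)\ge\lambda^Cw_i(y)$, by the form of $g$ and the bound $M_i''\le\gamma M_i'$. So the $\chi^2$-divergence of the new conditional law of $Z_i$ from the old one is $O(\pi^2\lambda^{-C}\PP[i\text{ eligible}\mid\cF])$. The squared total variation distance between product measures is at most the sum of these divergences.

Eligibility forces $\mu_h(O_i)\le2\ep$. By scaling and the finiteness of negative moments of $\mu_h$ \cite{RV},
\[
\PP[\mu_h(O_i)\le2\ep]\preceq\ep^{\beta/\gamma}(\lambda r)^{-\Psi(\beta/\gamma)}\le\lambda^{-C}r^{\beta^2/2}.
\]
The expected number of eligible indices is thus $O(\lambda^{-C}N)$. For $C_2$ large, the total variation distance tends to $0$.

\step{Step 3: the effect on the graph.} A replacement adds mass exactly $\ep$ inside $\eta(I)$. So $H_x\cup H_{x+\ep}$ is now divided into three cells, with both interior cuts in $\eta(I)$, and all other cells are unchanged. Since $I$ is free, the outer two cells inherit the edges from $H_x$ and $H_{x+\ep}$ to the other cells, and the middle cell has only two neighbors.

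The perturbed law is absolutely continuous with respect to the original one, so the rule \eqref{eq:adj} still applies. Under this rule, a vertex is adjacent to the nearest earlier and later vertices with a lower minimum of $L$, and these two are joined by an $L$-edge. The same holds for $R$. Hence the outer two cells are joined by a double edge. Electrically, the conductance of the edge $e_i=(x,x+\ep)$ has risen from $1$ to $5/2$.

Let $c(e)$ be the new conductances and $u'$ the new harmonic function. We have $c\,(du')^2\ge2\,du\,du'-(du)^2/c$ and $\sum du\,du'=\cE_D(u)$. So the energy increases by at least $\frac35\sum du(e_i)^2$, where the sum is over the replaced indices.

\step{Step 4: the gain.} By Lemma~\ref{lem:thick} and the random shift of the grid, with probability tending to $1$ at least $N\lambda^3/2$ squares contain a ball $B_r(z)$ satisfying (a) and (b). For each such square, independently, $O_i$ lies in the ball from (a) with probability at least a constant times $\lambda^4$. When it does, $i$ is tame, because $\eta$ visits $O_i$ only during $I$. Also (b) gives $|Z_i|\le C\log\lambda^{-1}$ and $e^{\gamma(Z_i^+-Z_i)}\le1+\lambda^{-C}$. So $i$ is eligible if $C_1$ is large, and $|du(e_i)|\ge\lambda r$.

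For small $\zeta$ we have $\pi N\lambda^7\to\infty$. With probability tending to $1$, at least a constant times $\pi N\lambda^7$ of these indices are replaced. The energy then increases by at least a constant times $\pi N\lambda^9r^2=\lambda^{C_2+9}r^2N^{1/2}$, as required.
\end{proof}

\end{document}
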